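\documentclass[a4paper,11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Sym}{\operatorname{Sym}}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\title[The $L^1$ distortion of groups of polynomial growth]{A formula for the $L^1$ distortion of groups of polynomial growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

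\begin{abstract}
We determine, up to a constant factor, the $L^1$ distortion of the ball of radius $n$ in every finitely generated group of polynomial growth. It is the value of an extremal problem for convex bodies in the horizontal layer of the asymptotic cone. As an application, the distortion can have order $(\log n)^\alpha$ for every rational $\alpha\in[1/4,1/2]$, and order $(\log n/\log\log n)^\alpha$ for every rational $\alpha\in[1/3,1/2)$.
\end{abstract}

\maketitle

\section{Introduction} \label{sect:introduction}

Quantitative rectifiability has made it possible to measure exactly how badly the Heisenberg groups embed in $L^1$. This paper treats the same embedding problem for an arbitrary finitely generated group $\Gamma$ of polynomial growth.

The distortion $c_p(\mathcal M)$ of a metric space $(\mathcal M,d)$ is the infimum of those $D$ for which some $f:\mathcal M\to L^p$ satisfies $d(x,y)/D\leq\|f(x)-f(y)\|_p\leq d(x,y)$. Let $B_\Gamma(n)$ be the ball of radius $n$ for a word metric, and assume that $\Gamma$ is not virtually abelian. The construction of P.~Assouad~\cite{Ass} gives $c_1(B_\Gamma(n))\lesssim(\log n)^{1/2}$. For the Heisenberg groups, J.~Cheeger and B.~Kleiner~\cite{CK} showed that $c_1(B_\Gamma(n))$ is unbounded, and a lower bound by a small power of $\log n$ followed in~\cite{CKN}. A.~Naor and R.~Young then found the true order, which is $(\log n)^{1/2}$ in dimension at least five~\cite{NY1} and $(\log n)^{1/4}$ in dimension three~\cite{NY2}. For general $\Gamma$, non-embeddability in $L^1$ was proved, without a rate, by S.~Eriksson-Bique, C.~Gartland, E.~Le Donne, L.~Naples and S.~Nicolussi-Golo~\cite{EGLNN}. S.-Y.~Ryoo~\cite{Ryoo} proved that $c_p(B_\Gamma(n))\asymp(\log n)^{1/\max\{p,2\}}$ for $1<p<\infty$, whatever $\Gamma$ is, and asked about $p=1$.

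For $p=1$ the answer depends on the group. Let $G$ be the Carnot group that is the asymptotic cone of $\Gamma$, let $V$ be its horizontal layer, and let $\B\subset V$ be a Euclidean unit ball. For a symmetric convex body $M\subset V$, let $\|g\|_M$ be the least time needed to go from the identity to $g\in G$ with velocity in $M$. If $K$ is such a body and $X\in\partial K$, let $M_K(X,\eps)=\{Y\in V: X\pm Y\in(1+\eps)K\}$. We set
\begin{equation} \label{e:betaG}
\beta_G(\eps)=\eps\,\inf_{\|g\|_\B=1}\ \inf_{\B/2\subset K\subset\B}\ \sup_{X\in\partial K}\ \|g\|_{M_K(X,\eps)}~.
\end{equation}
Up to constants $\|g\|_M$ is computed by linear algebra, see Lemma~\ref{lem:coordinates}. Thus~\eqref{e:betaG} only involves the Lie bracket of $G$ and convex bodies in $V$.

\begin{theorem} \label{thm:main}
Let $\Gamma$ be a finitely generated group of polynomial growth that is not virtually abelian, and let $G$ be its asymptotic cone. Then, with constants independent of $n\geq3$,
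\[
c_1(B_\Gamma(n))\asymp\frac1{\beta_G(1/\log n)}~.
\]
\end{theorem}

The counterpart for snowflakes of Carnot groups is Theorem~\ref{thm:snowflake}. When $\dim V=2$ we reduce~\eqref{e:betaG} to a problem about functions of one variable, Proposition~\ref{prop:rank-two}. Evaluating the formula gives the following.

\begin{theorem} \label{thm:examples}
\begin{itemize}
\item[$(i)$] For every rational $\alpha\in(1/4,1/2)$ there is a torsion-free nilpotent group $\Gamma$ with two generators such that $c_1(B_\Gamma(n))\asymp(\log n)^\alpha$.
\item[$(ii)$] For every rational $\alpha\in[1/3,1/2)$ there is such a group for which $c_1(B_\Gamma(n))\asymp(\log n/\log\log n)^\alpha$.
\item[$(iii)$] If $\Gamma$ is the group of $k\times k$ upper unitriangular integer matrices and $k\geq4$, then $c_1(B_\Gamma(n))\asymp(\log n)^{1/2}$.
\end{itemize}
\end{theorem}

There are two halves to the proof of Theorem~\ref{thm:main}. A good body $K$ yields a packing condition for the scales at which a function is far from being invariant in the direction $g$, Theorem~\ref{thm:packing}. If there is no good body, a fixed point argument yields a norm on $V^*$, and this norm drives the construction of an embedding, Theorem~\ref{thm:embedding}.

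The plan of the first half resembles that of S.~Rigot's proof~\cite{Rig} that sets with big pieces of intrinsic Lipschitz graphs satisfy the bilateral weak geometric lemma, which itself builds on~\cite[Part~IV]{DS}. There the non-flatness of a set in a ball is bounded by that of a model plus an error. The models obey a packing condition that is uniform in their direction, and the errors obey one of their own. Here sets are replaced by functions, the models are mollified functions, and the uniformity is over all norms on $V$. The errors are absorbed at the next scale. This replaces the John--Nirenberg argument of~\cite{Rig}, and no statement of that paper is needed.

Some other ideas have earlier sources. Elongated boxes that follow a surface, and the superposition of elongated bumps, are central in~\cite{NY2}. Building a bounded vector field one scale at a time goes back to A.~Uchiyama~\cite{Uch}, see also~\cite{BB}. Martingales of gradients are a known source of counterexamples to $L^1$ estimates~\cite{CFM}. The sets $M_K(X,\eps)$ are Macbeath regions~\cite{Mac}, whose slow variation is classical~\cite{ELR}, and the covering in Section~\ref{sect:slow} is modelled on~\cite[Section~1.4]{Hor}.

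Section~\ref{sect:preliminaries} fixes the notation. Section~\ref{sect:beta} contains the convex geometry, and Section~\ref{sect:slow} an iteration scheme that serves in both halves of the proof. These are carried out in Sections~\ref{sect:packing} and~\ref{sect:embedding} and combined in Section~\ref{sect:balls}. Theorem~\ref{thm:examples} is proved in Section~\ref{sect:examples}.

\section{Preliminaries} \label{sect:preliminaries}

We fix a Carnot group $G$ of step $s\geq2$ and identify it with its Lie algebra $V_1\oplus\dots\oplus V_s$. The product is $x\cdot y$, the identity is $0$, the dilations are $\delta_r$, and $Q$ is the homogeneous dimension. Lebesgue measure is a bi-invariant Haar measure. We put $V=V_1$ and $m=\dim V$, and we fix a Euclidean norm $|\cdot|$ on $V$, hence on $V^*$. Its unit ball in $V$ is $\B$. The constants $c,C$, and those implicit in $\lesssim$ and $\asymp$, depend only on $G$, and on $\Gamma$ and its word metric when these are present. By $L^1$ we mean $L^1(\mu)$ for some measure $\mu$.

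A \emph{body} in $V$ or $V^*$ is a compact convex set $M=-M$ with nonempty interior. It is the unit ball of a norm $\|\cdot\|_M$. Its support function is $h_M$ and its polar is $M^\circ=\{h_M\leq1\}$. Two bodies are \emph{$\lambda$-equivalent} if $\lambda^{-1}M\subset M'\subset\lambda M$.

A body $M\subset V$ defines a left-invariant Carnot--Carath\'eodory distance $d_M$, with open balls $B_M(x,r)$. We write $\|g\|_M=d_M(0,g)$, which extends the norm of $V$, and we omit the subscript when $M=\B$. We have $\|\delta_rg\|_M=r\|g\|_M$ and $|B_M(x,r)|=r^Q|B_M(0,1)|$. If $M'\subset\lambda M$ then $d_M\leq\lambda d_{M'}$.

The horizontal differential $Du(x)\in V^*$ of a smooth function is given by $Du(x)(X)=\frac{d}{dt}u(x\cdot tX)|_{t=0}$. Integration along a geodesic from $0$ to $z$ gives
\begin{equation} \label{e:translation}
\int_{B_M(x_0,r)}|u(x\cdot z)-u(x)|\,dx\leq t\int_{B_M(x_0,r+t)}h_M(Du)\quad\text{if }\|z\|_M\leq t~.
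\end{equation}

We need estimates that do not depend on $M$. Let $e=(e_1,\dots,e_m)$ be a basis of $V$, and let $E_e$ be the unit ball of the scalar product for which it is orthonormal. For $Z\in V_j$ let $|Z|_e$ be the least Euclidean norm of a family of coefficients expressing $Z$ as a linear combination of the brackets $[e_{i_1},[e_{i_2},\dots,e_{i_j}]\dots]$. Declaring the layers orthogonal, we get a Euclidean norm $|\cdot|_e$ on the Lie algebra.

\begin{lemma} \label{lem:coordinates}
For every basis $e$ and all $Z=Z_1+\dots+Z_s$ and $Z'$,
\[
|[Z,Z']|_e\lesssim|Z|_e|Z'|_e\quad\text{and}\quad\|Z\|_{E_e}\asymp\max_j|Z_j|_e^{1/j}~.
\]
\end{lemma}

\begin{proof}
In the free nilpotent Lie algebra of rank $m$ and step $s$, with its standard generators, both statements follow from homogeneity and compactness. Let $\pi$ be the graded morphism sending these generators to $e$. Then $|Z_j|_e$ is the least norm of a preimage of $Z_j$. Since horizontal curves lift, $\|Z\|_{E_e}$ is the least distance from $0$ to a preimage of $Z$. Hence both statements pass to $G$ with the same constants.
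\end{proof}

By John's theorem~\cite{John}, the ellipsoid $E$ of maximal volume in a body $M$ satisfies $E\subset M\subset\sqrt mE$. So Lemma~\ref{lem:coordinates} applies to every $d_M$. We also use the non-symmetric version: a compact convex set with nonempty interior lies between $X+E$ and $X+mE$ for some point $X$ and some centered ellipsoid $E$.

\begin{lemma} \label{lem:bump}
Let $M\subset V$ be a body.
\begin{itemize}
\item[$(i)$] If $\|x\|_M\leq21$ and $\|y\|_M\leq1$ then $d_M(x,y\cdot x)\lesssim\|y\|_M^{1/s}$.
\item[$(ii)$] For $\rho\in(0,1]$ there is a smooth $\varphi\geq0$ supported in $B_M(0,\rho)$, with $\int\varphi=|B_M(0,1)|$, such that the functions $y\mapsto\varphi(y\cdot x)$, $\|x\|_M\leq21$, are $C_\rho$-Lipschitz for $d_M$, and $D\varphi$ is $C_\rho$-Lipschitz from $d_M$ to $h_M$. The constant $C_\rho\geq1$ does not depend on $M$.
\end{itemize}
\end{lemma}

\begin{proof}
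Choose $e$ with $E_e\subset M\subset\sqrt mE_e$. By Lemma~\ref{lem:coordinates},
\[
|x^{-1}\cdot y\cdot x|_e=|\exp(-\ad_x)y|_e\lesssim|y|_e\lesssim\|y\|_M~,
\]
which gives $(i)$. In orthonormal coordinates for $|\cdot|_e$, the Baker--Campbell--Hausdorff formula is a polynomial with coefficients bounded independently of $M$. The ball $B_M(0,22)$ lies in a Euclidean ball of radius $C$, and $B_M(0,\rho)$ contains one of radius $c\rho^s$. A normalized standard bump function on the latter satisfies $(ii)$.
\end{proof}

\section{The numbers $\beta_\eps$} \label{sect:beta}

\subsection{Definitions}

For a body $K\subset V$, $X\neq0$ and $\eps\in(0,1]$, consider the body
\[
M_K(X,\eps)=\{Y\in V:\|X\pm Y\|_K\leq(1+\eps)\|X\|_K\}~,
\]
where the inequality is required for both signs.

\begin{definition} \label{def:beta}
For $g\in G$ and $\eps\in(0,1]$ we set
\[
\beta_\eps(g)=\eps\,\inf_{\B/2\subset K\subset\B}\ \sup_{X\in\partial K}\|g\|_{M_K(X,\eps)}~,\qquad\beta_G(\eps)=\inf_{\|g\|=1}\beta_\eps(g)~.
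\]
\end{definition}

Clearly $\beta_\eps(\delta_rg)=r\beta_\eps(g)$. For $X\in\partial K$ we have $\eps K\subset M_K(X,\eps)$. If $X$ is a point of $K$ farthest from $0$, the parallelogram law gives $M_K(X,\eps)\subset2\sqrt\eps\,\B$. By convexity, $M_K(X,\eps)\subset M_K(X,\lambda\eps)\subset\lambda M_K(X,\eps)$ for $1\leq\lambda\leq1/\eps$. Therefore
\begin{equation} \label{e:beta-basic}
\tfrac12\sqrt\eps\,\|g\|\leq\beta_\eps(g)\leq2\|g\|\quad\text{and}\quad\beta_\eps(g)\leq\beta_{\lambda\eps}(g)\leq\lambda\beta_\eps(g)~.
\end{equation}

By Lemma~\ref{lem:coordinates}, the components $g_j$ of $g$ satisfy $\beta_\eps(g_j)\lesssim\beta_\eps(g)$, and one of them satisfies $\|g_j\|\gtrsim\|g\|$. For $Z\in V\setminus\{0\}$ the choice $X=Z/\|Z\|_K$ shows that $\beta_\eps(Z)\geq\|Z\|$. Hence
\begin{equation} \label{e:layers}
\beta_G(\eps)\asymp\inf\{\beta_\eps(Z):Z\in V_j,\ j\geq2,\ \|Z\|=1\}~.
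\end{equation}

The next lemma is our way of bounding $\beta_\eps$ from above.

\begin{lemma} \label{lem:criterion}
Let $g\in G$, $\Lambda>0$ and $\eps\in(0,1]$.
\begin{itemize}
\item[$(i)$] If $M=\sum t_iM_i$ is a finite convex combination of bodies with $\|g\|_{M_i}\leq\Lambda$, then $\|g\|_M\leq m\Lambda$.
\item[$(ii)$] Let $K'\subset2\B$ be nonempty, convex and symmetric. Assume that for each $X\in K'$ there is a body $M$ with $\|g\|_M\leq\Lambda$ and $X+M\subset\overline{K'}+\eps\B$. Then $\beta_\eps(g)\leq4\eps\Lambda$.
\end{itemize}
\end{lemma}

\begin{proof}
An Auerbach basis provides $\xi_1,\dots,\xi_m\in M^\circ$ such that $\|Y\|_M\leq\sum_l|\xi_l(Y)|$ for all $Y\in V$. Since $\sum_it_i\sum_lh_{M_i}(\xi_l)\leq m$, some $i$ satisfies $\sum_lh_{M_i}(\xi_l)\leq m$. Then $M_i\subset mM$, which proves $(i)$.

For $(ii)$ let $K=(\overline{K'}+2\B)/4$, so that $\B/2\subset K\subset\B$. Every $X\in\partial K$ belongs to $(X'+\eps\B+2\B)/4$ for some $X'\in K'$. If $M$ is the body attached to $X'$, then $X+M/4\subset K+\eps\B/2\subset(1+\eps)K$. Thus $M/4\subset M_K(X,\eps)$.
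\end{proof}

\subsection{Dependence on $\eps$}

The following decay will let us add up embeddings that work on different ranges of scales.

\begin{proposition} \label{prop:decay}
For $\eps\in(0,1]$ and $k\geq1$ we have $\beta_G(\eps/k)\lesssim k^{-1/(2s)}\beta_G(\eps)$.
\end{proposition}

\begin{proof}
By~\eqref{e:beta-basic} and~\eqref{e:layers} it suffices to prove the corresponding bound for $\beta_{\eps/k}(Z)$, where $k$ is an integer and $0\neq Z\in V_j$, $j\geq2$. Take $K$ optimal for $\beta_\eps(Z)$ within a factor $2$. For $X\in\partial K$ let $E_X$ be the John ellipsoid of $M_K(X,\eps)$. Then $E_{-X}=E_X$ and $\|Z\|_{E_X}\lesssim\beta_\eps(Z)/\eps$. For $0\leq i\leq k$ put
\[
t_i=\frac12+\frac i{2k}~,\qquad K_i=\conv\bigcup_{X\in\partial K}(X+t_iE_X)~.
\]
We have $K\subset K_i\subset(1+\eps)K$.

Let $i<k$ and $Y\in X+t_iE_X$. Choose a basis $e$ with $E_e=E_X$ and $Y-X\in\R e_1$. Set $e'_1=e_1/(5k)$ and $e'_l=e_l/(5\sqrt k)$ for $l\geq2$. Since
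\[
\Big(t_i+\frac1{5k}\Big)^2+\frac1{25k}\leq t_i^2+\frac1{2k}\leq t_{i+1}^2~,
\]
we have $Y+E_{e'}\subset K_{i+1}$. A nonzero bracket of length $j$ contains a letter other than $e_1$, so $|Z|_{e'}\lesssim k^{j-1/2}|Z|_e$. By Lemma~\ref{lem:coordinates},
\[
\|Z\|_{E_{e'}}\leq\Lambda:=Ck^{1-1/(2s)}\beta_\eps(Z)/\eps~.
\]

Let $K'=(K_0+\dots+K_{k-1})/k$ and $K''=(K_1+\dots+K_k)/k$. Taking convex combinations and using Lemma~\ref{lem:criterion}~$(i)$, we find for every $Y\in K'$ a body $M$ with $\|Z\|_M\leq m\Lambda$ and $Y+M\subset K''$. Moreover $h_{K''}-h_{K'}=(h_{K_k}-h_{K_0})/k\leq\eps h_\B/k$, that is, $K''\subset\overline{K'}+(\eps/k)\B$. Lemma~\ref{lem:criterion}~$(ii)$ gives $\beta_{\eps/k}(Z)\leq4m\Lambda\eps/k$.
\end{proof}

\subsection{A dual description}

For a norm $\psi$ on $V^*$, $\xi\neq0$ and $\eps\in(0,1]$, let
\[
S_\psi(\xi,\eps)=\{\eta\in V^*:\psi(\xi+\eta)+\psi(\xi-\eta)\leq(2+\eps)\psi(\xi)\}~.
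\]
This is a body, since the triangle inequality gives
\begin{equation} \label{e:size-S}
\{\psi\leq\eps\psi(\xi)/2\}\subset S_\psi(\xi,\eps)\subset\{\psi\leq3\psi(\xi)/2\}~.
\end{equation}

\begin{proposition} \label{prop:dual}
Let $g\neq0$ and $\eps\in(0,1/2]$. There are a norm $\psi$ on $V^*$ with $|\cdot|/2\leq\psi\leq|\cdot|$ and a vector $\xi_0$ with $|\xi_0|=1$ and $\psi(\xi_0)=1/2$ such that
\[
\|g\|_{S_\psi(\xi,\eps)^\circ}\gtrsim\beta_\eps(g)\,\big(|\xi|-\psi(\xi)\big)\quad\text{for all }\xi\neq0~.
\]
\end{proposition}

\begin{proof}
After a dilation we may assume that $\beta_\eps(g)=5m\eps$. For a body $K$, let $K^g$ be the set of all $X$ such that $X+M\subset K$ for some body $M$ with $\|g\|_M\leq1$. The map
\[
K\mapsto\overline{\conv}\,\big(\B/2\cup((1-\eps)K^g+\eps\B)\big)
\]
preserves inclusion on the complete lattice of bodies between $\B/2$ and $\B$. By the Knaster--Tarski theorem it has a fixed point $K$. We let $\psi=h_K$.

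Suppose that $\psi(\xi)>|\xi|/2$ for all $\xi\neq0$. Then $K'=\conv K^g$ is nonempty and $\psi=(1-\eps)h_{K'}+\eps h_\B$, so $K\subset\overline{K'}+\eps\B$. The two parts of Lemma~\ref{lem:criterion} give $\beta_\eps(g)\leq4m\eps$, which is false. Hence $\xi_0$ exists.

Now fix $\xi$ and put $\sigma=\eps(|\xi|-\psi(\xi))$. We may assume that $\sigma>0$. If $X\in K^g$ then $(1-\eps)\xi(X)+\eps|\xi|\leq\psi(\xi)$, and so $\xi(X)\leq\psi(\xi)-\sigma$. Thus the cap
\[
\mathcal C=\{X\in K:\xi(X)\geq\psi(\xi)-\sigma/2\}
\]
does not meet $K^g$. Choose a point $X$ and a centered ellipsoid $E$ with $X+E\subset\mathcal C\subset X+mE$. Since $X\notin K^g$, we have $\|g\|_E>1$.

Let $\eta\in\frac\sigma{4m}E^\circ$, and let $X_0\in K$ satisfy $\xi(X_0)=\psi(\xi)$. The oscillation of $\eta$ on $\mathcal C$ is at most $\sigma/2$. So the function $Y\mapsto(\xi+\eta)(Y-X_0)$ is at most $\sigma/2$ on $\mathcal C$, and it is nonpositive on the base $\mathcal C\cap\{\xi=\psi(\xi)-\sigma/2\}$. It is then nonpositive on $K\setminus\mathcal C$, because a segment from $X_0$ to this set crosses the base. Hence $\psi(\xi+\eta)\leq\psi(\xi)+\eta(X_0)+\sigma/2$. Adding the same inequality for $-\eta$ and using $\sigma\leq\eps\psi(\xi)$, we get $\eta\in S_\psi(\xi,\eps)$. Therefore $S_\psi(\xi,\eps)^\circ\subset\frac{4m}\sigma E$ and $\|g\|_{S_\psi(\xi,\eps)^\circ}\geq\sigma/(4m)$.
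\end{proof}

\section{Slowly varying bodies} \label{sect:slow}

In both halves of the proof we build a map $w$ from $G$ to $V$ or $V^*$, one scale at a time. The current value of $w$ dictates the shape of the balls used at the next scale.

\begin{definition} \label{def:slow}
Let $W$ be $V$ or $V^*$, and let bodies $A(w)\subset W$ and $M(w)\subset V$ be given for each $w\in W\setminus\{0\}$. The pair $(A,M)$ \emph{varies slowly} if $w'\in w+A(w)/20$ implies that $w'\neq0$, that $A(w')$ is $2$-equivalent to $A(w)$, and that $M(w')$ is $4$-equivalent to $M(w)$. A map $w:G\to W\setminus\{0\}$ is then called \emph{$r$-regular} if
\[
\|w(y)-w(x)\|_{A(w(x))}\leq\frac{d_{M(w(x))}(x,y)}{1000\,r}\quad\text{whenever }d_{M(w(x))}(x,y)\leq50r~.
\]
\end{definition}

\begin{lemma} \label{lem:slow}
Let $\eps\in(0,1]$. The following pairs vary slowly.
\begin{itemize}
\item[$(i)$] $A(X)=M(X)=M_K(X,\eps)$, where $K\subset V$ is a body.
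\item[$(ii)$] $A(\xi)=S_\psi(\xi,\eps)$ and $M(\xi)=\|g\|_{A(\xi)^\circ}\,A(\xi)^\circ$, where $\psi$ is a norm on $V^*$ and $g\neq0$.
\end{itemize}
\end{lemma}

\begin{proof}
We claim that in both cases $w'\in w+A(w)/10$ implies $w'\neq0$ and $A(w)/2\subset A(w')$. If $w'\in w+A(w)/20$, the claim gives $w\in w'+A(w')/10$, so it also applies with $w$ and $w'$ exchanged. This proves the condition on $A$, and the one on $M$ follows.

In case $(i)$ let $\|X\|_K=1$. By convexity, $|\|X+Y\|_K-1|\leq t\eps$ for $Y\in tA(X)$ and $t\leq1$. So if $X'\in X+A(X)/10$ and $Y\in A(X)/2$, then $X'\neq0$ and
\[
\|X'\pm Y\|_K\leq1+3\eps/5\leq(1+\eps)(1-\eps/10)\leq(1+\eps)\|X'\|_K~.
\]

In case $(ii)$ let $\psi(\xi)=1$, $\xi'=\xi+\eta'$ with $\eta'\in A(\xi)/10$, and $\eta\in A(\xi)/2$. By~\eqref{e:size-S}, $\psi(\xi')\geq17/20$. Subtracting from $\psi$ a supporting linear function at $\xi$, we obtain a convex function $q\geq0$ with $q(\xi)=0$ and $q(\xi+\zeta)+q(\xi-\zeta)\leq\eps$ for $\zeta\in A(\xi)$. Since $\xi'\pm\eta=\frac1{10}(\xi+10\eta')+\frac12(\xi\pm2\eta)+\frac25\xi$,
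\[
\psi(\xi'+\eta)+\psi(\xi'-\eta)-2\psi(\xi')\leq q(\xi'+\eta)+q(\xi'-\eta)\leq\tfrac7{10}\eps\leq\eps\psi(\xi')~.\qedhere
\]
\end{proof}

\begin{proposition} \label{prop:iteration}
There are $P,\kappa>0$, depending only on $G$, with the following property. Let $(A,M)$ vary slowly and let $w$ be $r$-regular. Then there are countably many points $x_j$ such that, with $A_j=A(w(x_j))$, $M_j=M(w(x_j))$ and $B_j(t)=B_{M_j}(x_j,tr)$, the following holds.
\begin{itemize}
\item[$(i)$] If $x\in B_j(50)$ then $A(w(x))$ is $2$-equivalent to $A_j$ and $M(w(x))$ is $4$-equivalent to $M_j$.
\item[$(ii)$] The balls $B_j(1)$ are disjoint, the balls $B_j(17)$ cover $G$, the balls $B_j(25)$ form a locally finite family, and no point lies in more than $P$ of the balls $B_j(50)$.
\item[$(iii)$] Let $v_j:G\to A_j$ vanish outside $B_j(25)$ and be $r^{-1}$-Lipschitz from $d_{M_j}$ to $\|\cdot\|_{A_j}$. Then $v=\kappa\sum_jv_j$ satisfies $v(x)\in A(w(x))/20$ for all $x$, and $w+v$ is $(r/L)$-regular for every $L\geq16000$.
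\end{itemize}
\end{proposition}

\begin{proof}
Take a maximal family of points for which the $B_j(1)$ are disjoint. Assertion $(i)$ follows from Definition~\ref{def:slow}. Fix $x$ and write $d_x=d_{M(w(x))}$. If $d_x(x,y)\leq r$ and $y\in B_j(25)$, then $M(w(y))$ is $4$-equivalent to both $M(w(x))$ and $M_j$, so
\begin{equation} \label{e:neighbours}
d_{M_j}(x,y)\leq16r\quad\text{and}\quad x\in B_j(50)~.
\end{equation}
By maximality some such $y$ lies in some $B_j(1)$, and then $x\in B_j(17)$. If $x\in B_j(50)$, then $B_j(1)$ contains a $d_x$-ball of radius $r/4$ and lies in the $d_x$-ball with center $x$ and radius $204r$. Hence there are at most $P=816^Q$ such indices. Together with~\eqref{e:neighbours} this proves $(ii)$.

Let $\kappa=1/(40P)$. By $(i)$, $(ii)$ and~\eqref{e:neighbours}, we have $v(x)\in A(w(x))/20$ and $\|v(y)-v(x)\|_{A(w(x))}\leq d_x(x,y)/r$ when $d_x(x,y)\leq r$. Put $w'=w+v$ and $d'_x=d_{M(w'(x))}$. If $d'_x(x,y)\leq50r/L$, then $d_x(x,y)\leq4d'_x(x,y)\leq r$ and
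\[
\|w'(y)-w'(x)\|_{A(w'(x))}\leq\frac{4d_x(x,y)}r\leq\frac{16d'_x(x,y)}r\leq\frac{d'_x(x,y)}{1000\,r/L}~.\qedhere
\]
\end{proof}

\section{A packing condition} \label{sect:packing}

The first half of the proof is the following estimate for an average over $1/\eps$ consecutive scales.

\begin{theorem} \label{thm:packing}
There is $L\geq16000$, depending only on $G$, such that for all $\eps\in(0,1]$, $g\in G$, $r>0$ and $u\in C_c^\infty(G)$ we have, with $r_i=rL^{-i}$,
\[
\eps\sum_{0\leq i\leq1/\eps}\frac1{r_i}\int_G|u(x\cdot\delta_{r_i}g)-u(x)|\,dx\lesssim\beta_\eps(g)\int_G|Du|~.
\]
\end{theorem}

\subsection{Comparison with a smooth model}

We set
\[
\osc_Mu(x,r)=\frac1{|B_M(0,r)|}\int_{B_M(0,r)}|u(x\cdot z)-u(x)|\,dz~.
\]
The next lemma plays the part of the comparison between bilateral $\beta$-numbers in~\cite[Section~4.3]{Rig}. It is essential that its last constant does not depend on $\eta$.

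\begin{lemma} \label{lem:comparison}
For every $\eta\in(0,1)$ there is $C(\eta)$ with the following property. Let $M\subset V$ be a body, $u$ a smooth function, $x_0\in G$ and $r>0$. There is a map $Y:G\to M$, vanishing outside $B_M(x_0,25r)$ and $r^{-1}$-Lipschitz from $d_M$ to $\|\cdot\|_M$, such that whenever $\|z\|_M\leq4r$,
\begin{multline*}
\int_{B_M(x_0,17r)}|u(x\cdot z)-u(x)|\,dx\\
\leq C(\eta)\,r\int_GDu(Y)+2^{Q+2}\int_{B_M(x_0,25r)}\osc_Mu(x,\eta r)\,dx~.
\end{multline*}
\end{lemma}

\begin{proof}
We may take $x_0=0$ and $r=1$. Write $B(t)=B_M(0,t)$ and normalize the measure by $|B(1)|=1$. By Lemma~\ref{lem:bump}~$(i)$ there is $\rho\in(0,1]$, independent of $M$, such that $d_M(x,y\cdot x)<\eta/2$ for $x\in B(21)$ and $y\in B(\rho)$. Let $\varphi$ be given by Lemma~\ref{lem:bump}~$(ii)$ and set
\[
\widetilde u(x)=\int\varphi(y)u(y\cdot x)\,dy~,\quad\text{so that}\quad D\widetilde u(x)=\int\varphi(y)Du(y\cdot x)\,dy~.
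\]
Choose a measurable $Y_0:B(21)\to M$ with $D\widetilde u(Y_0)=h_M(D\widetilde u)$, and let
\[
Y_1(y)=\int_{B(21)}\varphi(y\cdot x^{-1})Y_0(x)\,dx~.
\]
This map takes values in $M$, vanishes outside $B(22)$, and is $21^QC_\rho$-Lipschitz. We let $Y=Y_1/(21^QC_\rho)$. By~\eqref{e:translation},
\[
\int_{B(17)}|\widetilde u(x\cdot z)-\widetilde u(x)|\,dx\leq4\int_{B(21)}D\widetilde u(Y_0)=4\int_GDu(Y_1)~.
\]

Replacing $\widetilde u$ by $u$ on the left costs at most $2\int_{B(21)}|\widetilde u-u|$. For $x\in B(21)$ and $y\in B(\rho)$, the ball $B_M(x,\eta/2)$ lies in both $B_M(x,\eta)$ and $B_M(y\cdot x,\eta)$. Averaging the triangle inequality over this ball gives
\[
|u(y\cdot x)-u(x)|\leq2^Q\big(\osc_Mu(y\cdot x,\eta)+\osc_Mu(x,\eta)\big)~.
\]
Hence $\int_{B(21)}|\widetilde u-u|\leq2^{Q+1}\int_{B(22)}\osc_Mu(x,\eta)\,dx$.
\end{proof}

\subsection{Summation over the scales}

\begin{proof}[Proof of Theorem~\ref{thm:packing}]
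Let $g\neq0$. Dilating $g$ and changing $r$, we may assume that $\beta_\eps(g)=\eps/2$. Choose $\B/2\subset K\subset\B$ with $\|g\|_{M_K(X,\eps)}\leq1$ for all $X\in\partial K$, and use the pair in Lemma~\ref{lem:slow}~$(i)$. Let $N=\lfloor1/\eps\rfloor$ and $\eta=1/(16L)$, where $L$ is fixed below.

We define $r_i$-regular maps $X_i:G\to V\setminus\{0\}$, starting from a constant $X_0\in\partial K$. Given $X_i$, let $M^i_j$ and $B^i_j(t)$ be the bodies and balls of Proposition~\ref{prop:iteration}. Let $Y^i_j$ be the map that Lemma~\ref{lem:comparison} attaches to $B^i_j(1)$, and set
\[
X_{i+1}=X_i+\kappa\sum_jY^i_j~.
\]
Each step multiplies $\|X_i(x)\|_K$ by a factor between $1-\eps/20$ and $1+\eps/20$. So for $i\leq N+1$ we have $1/2\leq\|X_i\|_K\leq2$, and consequently
\[
|X_i|\leq2~,\qquad M^i_j\subset4\B~,\qquad\|\delta_{r_i}g\|_{M^i_j}\leq2r_i~.
\]

Put
\begin{align*}
a_i&=\frac1{r_i}\sum_j\int_{B^i_j(17)}\osc_{M^i_j}u(x,4r_i)\,dx~,\\
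b_i&=\frac1{r_i}\int_G|u(x\cdot\delta_{r_i}g)-u(x)|\,dx~.
\end{align*}
By~\eqref{e:translation} and the bounded overlap, $a_i\lesssim\int|Du|$ for $i\leq N+1$. We use Lemma~\ref{lem:comparison} twice, once with $z=\delta_{r_i}g$ and once averaged over $z$. Summing over $j$ gives
\[
a_i+b_i\leq\frac{2C(\eta)}\kappa\int_GDu(X_{i+1}-X_i)+\frac{2^{Q+3}}{r_i}\sum_j\int_{B^i_j(25)}\osc_{M^i_j}u\Big(x,\frac{r_{i+1}}{16}\Big)\,dx~.
\]
If $x\in B^i_j(25)\cap B^{i+1}_l(17)$, then $M^i_j$ and $M^{i+1}_l$ are $64$-equivalent, as one sees by passing through $M(X_i(x))$ and $M(X_{i+1}(x))$. Hence
\[
\osc_{M^i_j}u(x,r_{i+1}/16)\leq64^{2Q}\osc_{M^{i+1}_l}u(x,4r_{i+1})~.
\]
By Proposition~\ref{prop:iteration}~$(ii)$, the last term in the bound for $a_i+b_i$ is thus at most $C_0a_{i+1}/L$, with $C_0=2^{Q+3}64^{2Q}P$. We fix $L=\max\{C_0,16000\}$. The sum over $i$ then telescopes:
\[
\sum_{i=0}^Nb_i\leq\frac{2C(\eta)}\kappa\int_GDu(X_{N+1}-X_0)+a_{N+1}\lesssim\int_G|Du|~.\qedhere
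\]
\end{proof}

\subsection{Maps into $L^1$}

As in~\cite{NY1}, the scalar inequality integrates to an obstruction for maps into $L^1$.

\begin{proposition} \label{prop:collapse}
There is $C_1$, depending only on $G$, with the following property. Let $\eps\in(0,1]$, $\|g\|=1$ and $R=e^{C_1/\eps}$. Let $f:B(0,R)\to L^1$ satisfy $\|f(x)-f(y)\|_1\leq d(x,y)+1$. Then there are $x\in B(0,R/4)$ and $t\in[e^{1/\eps},R/4]$ such that
\[
\|f(x\cdot\delta_tg)-f(x)\|_1\lesssim\beta_\eps(g)\,t~.
\]
\end{proposition}

\begin{proof}
Let $C_1=1+\log(4L)$ and assume that $f(0)=0$. Take a maximal $1$-separated set $\{y_j\}$ in $G$ and a smooth partition of unity $(\chi_j)$, subordinate to the balls $B(y_j,2)$, with $|D\chi_j|\lesssim1$. Let $\chi:G\to[0,1]$ be smooth, equal to $1$ on $B(0,R/2)$ and supported in $B(0,3R/4)$, with $|D\chi|\lesssim1/R$. The finite sum $F=\chi\sum_j\chi_jf(y_j)$ satisfies $\|F-f\|_1\leq3$ on $B(0,R/2)$. Since $\sum_jD\chi_j=0$, the functions $u_\omega(x)=F(x)(\omega)$ satisfy $\int|Du_\omega(x)|\,d\mu(\omega)\lesssim1$ for all $x$.

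Apply Theorem~\ref{thm:packing} to each $u_\omega$, with $r=R/4$, and integrate in $\omega$. We obtain $i\leq1/\eps$ and $x\in B(0,R/4)$ such that $\|F(x\cdot\delta_{r_i}g)-F(x)\|_1\lesssim\beta_\eps(g)r_i$. We have $r_i\geq e^{1/\eps}$, hence $\beta_\eps(g)r_i\gtrsim1$ by~\eqref{e:beta-basic}. So the same bound holds for $f$.
\end{proof}

\section{An optimal embedding} \label{sect:embedding}

The second half of the proof shows that Proposition~\ref{prop:collapse} is sharp, in all directions simultaneously.

\begin{theorem} \label{thm:embedding}
For every $\eps\in(0,1/2]$ there is $f:G\to L^1$ such that, for all $x\in G$, $t>0$ and $\|g\|=1$,
\[
\beta_\eps(g)\,t^{1-\eps}\lesssim\|f(x\cdot\delta_tg)-f(x)\|_1\leq t^{1-\eps}~.
\]
\end{theorem}

We fix $\eps$. Let $\mathcal R$ be the set of functions $\rho:G\to[0,\infty)$ such that $\rho(z)\leq\|z\|^{1-\eps}$, $\rho(\delta_tz)=t^{1-\eps}\rho(z)$, and $\rho(y^{-1}\cdot z)=\|f(y)-f(z)\|_1$ for some $f:G\to L^1$. This set is convex, and its elements are subadditive and continuous. Theorem~\ref{thm:embedding} is the conjunction of Propositions~\ref{prop:one-direction} and~\ref{prop:all-directions}.

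\subsection{One direction}

\begin{proposition} \label{prop:one-direction}
If $\|g\|=1$, there is $\rho\in\mathcal R$ with $\rho(g)\gtrsim\beta_\eps(g)$.
\end{proposition}

\begin{proof}
Let $\psi$ and $\xi_0$ be given by Proposition~\ref{prop:dual}, and use the pair $(A,M)$ in Lemma~\ref{lem:slow}~$(ii)$. Write $\lambda(\xi)=\|g\|_{A(\xi)^\circ}$. The definition of $M$ and~\eqref{e:size-S} give
\begin{equation} \label{e:size-M}
\|g\|_{M(\xi)}=1~,\qquad A(\xi)=\lambda(\xi)M(\xi)^\circ~,\qquad\tfrac\eps6\B\subset M(\xi)\subset\tfrac6\eps\B~.
\end{equation}
Let $N=\lceil1/\eps\rceil$ and $r_i=\eps L^{-i}/108$. We construct random smooth functions $u_0,\dots,u_N$ such that $\xi_i=Du_i$ is $r_i$-regular. Let $u_0$ be the composition of $\xi_0$ with the projection $G\to V$, so that $Du_0$ is the constant $\xi_0$.

Given $u_i$, apply Proposition~\ref{prop:iteration} to $\xi_i$. Let $J$ be the set of $j$ for which $B_j(17)$ meets $B(0,1)$. By~\eqref{e:size-M} the disjoint balls $B_j(1)$, $j\in J$, lie in $B(0,2)$ and have volume bounded below, so $J$ is finite. Let $\varphi_j$ be the function of Lemma~\ref{lem:bump}~$(ii)$ for the body $M_j$ and the radius $1$, divided by the constant in that lemma. With $\lambda_j=\lambda(\xi_i(x_j))$ we set
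\[
\phi_j(x)=r_i\lambda_j\,\varphi_j\big(\delta_{1/r_i}(x_j^{-1}\cdot x)\big)~,\qquad u_{i+1}=u_i+\kappa\sum_{j\in J}\sigma_j\phi_j~,
\]
where the $\sigma_j$ are new independent symmetric signs. By~\eqref{e:size-M}, the maps $\sigma_jD\phi_j$ satisfy the assumptions of Proposition~\ref{prop:iteration}~$(iii)$. So $\xi_{i+1}$ is $r_{i+1}$-regular. The probability space is finite, and $u=u_N-u_0$ is supported in $B(0,2)$.

Fix $x$. Conditionally on the first $i$ steps, $\xi_{i+1}(x)-\xi_i(x)$ is symmetric and lies in $A(\xi_i(x))/20$. Hence $\E\,\xi_i(x)=\xi_0$ and $\E\,\psi(\xi_{i+1}(x))\leq(1+\eps/40)\,\E\,\psi(\xi_i(x))$. It follows that, for $i\leq N$,
\begin{equation} \label{e:martingale}
\E\,|\xi_i(x)|\geq1\quad\text{and}\quad\E\,\psi(\xi_i(x))\leq\tfrac12e^{1/20}\leq\tfrac35~.
\end{equation}
In particular $\E\int|Du|\lesssim1$. Define
\[
\rho_0(z)=\E\int_G|u(x\cdot z)-u(x)|\,dx~.
\]
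By~\eqref{e:translation}, $\rho_0(z)\lesssim\|z\|$. Also $\rho_0(z)\leq2\,\E\int|u|$, with equality when $\|z\|=4$. Thus $\rho_0(z)\lesssim\min\{\|z\|,1\}$.

Now let $i<N$, $t\geq2r_i$ and $z=\delta_tg$, and condition on the first $i$ steps. If $x\in B_j(1)$ with $j\in J$, then $x\cdot z\notin B_j(1)$ by~\eqref{e:size-M}. So $\sigma_j$ appears in $u_{i+1}(x\cdot z)-u_{i+1}(x)$ with coefficient $-\kappa\phi_j(x)$. The later steps have conditional mean zero, and $\E|a+\sigma_jb|\geq|b|$ for all $a,b\in\R$. By Jensen's inequality the conditional expectation of $|u(x\cdot z)-u(x)|$ is therefore at least $\kappa\phi_j(x)$. Moreover, by Propositions~\ref{prop:iteration} and~\ref{prop:dual},
\[
\sum_{j\in J}\int\phi_j\gtrsim r_i\sum_{j\in J}\lambda_j|B_j(17)|\gtrsim r_i\beta_\eps(g)\int_{B(0,1)}\big(|\xi_i|-\psi(\xi_i)\big)~.
\]
Taking expectations and using~\eqref{e:martingale}, we get $\rho_0(\delta_tg)\gtrsim r_i\beta_\eps(g)$.

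Finally let
\[
\rho(z)=\eps\int_0^\infty\rho_0(\delta_tz)\,t^{\eps-2}\,dt~.
\]
This function is homogeneous of degree $1-\eps$, and $\rho(z)\lesssim1$ when $\|z\|=1$. It comes from the map sending $z$ to $u(x\cdot\delta_tz)-u(x)$, seen as an integrable function of $x$, $t$ and the signs. Hence $c\rho\in\mathcal R$. Since $r_i^\eps\gtrsim1$ for $i<N$, each of the $N$ disjoint intervals $[2r_i,4r_i]$ contributes at least $c\eps\beta_\eps(g)$ to $\rho(g)$.
\end{proof}

\subsection{All directions}

\begin{proposition} \label{prop:all-directions}
There is $\rho\in\mathcal R$ such that $\rho'\lesssim\rho$ for all $\rho'\in\mathcal R$.
\end{proposition}

\begin{proof}
Let $v(\rho)=|\{\rho\leq1\}|$, which is at least $|B(0,1)|$. By Proposition~\ref{prop:one-direction} and compactness, an average of finitely many elements of $\mathcal R$ is positive on the unit sphere. So $\inf v<\infty$, and we choose $\rho$ with $v(\rho)\leq2\inf v$.

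Let $\rho'\in\mathcal R$ and $\rho''=(\rho+\rho')/2$. Suppose that $\rho(g)\leq1$ and $\rho''(g)\geq3k$ for an integer $k\geq1$. For $1\leq j\leq k$ choose $t_j\leq1$ with $\rho''(\delta_{t_j}g)=3j$. The sets $\delta_{t_j}g\cdot\{\rho''\leq1\}$ are disjoint and lie in $\{\rho\leq3\}$. Therefore $kv(\rho'')\leq9^Qv(\rho)$, and so $k\leq2\cdot9^Q$. Thus $\rho'\lesssim1$ on $\{\rho\leq1\}$, and homogeneity concludes the proof.
\end{proof}

\section{Distortion of snowflakes and balls} \label{sect:balls}

We first put the two halves together in the Carnot group itself.

\begin{theorem} \label{thm:snowflake}
For $\eps\in(0,1/2]$ we have $c_1(G,d^{1-\eps})\asymp1/\beta_G(\eps)$.
\end{theorem}

\begin{proof}
The upper bound is contained in Theorem~\ref{thm:embedding}. The lower bound follows from Proposition~\ref{prop:collapse}, because $d^{1-\eps}\leq d+1$ and $t^{1-\eps}\geq e^{-C_1}t$ for $t\leq e^{C_1/\eps}$.
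\end{proof}

Now let $\Gamma$ be as in Theorem~\ref{thm:main}, with word metric $d_\Gamma$. By the theorems of M.~Gromov~\cite{Gro} and A.~Malcev~\cite{Mal}, $\Gamma$ is quasi-isometric to a non-abelian simply connected nilpotent Lie group. We identify this group with its Lie algebra $\mathfrak n$ and write $*$ for its product. Let $V_j$ be a complement of $\mathfrak n^{j+1}$ in the $j$-th term $\mathfrak n^j$ of the lower central series. Keeping only the $V_{i+j}$-component of the bracket of $V_i$ with $V_j$ defines a Carnot group on the same vector space, and this is the asymptotic cone $G$~\cite{Pan}. By a theorem of Y.~Guivarc'h~\cite{Gui}, see also~\cite{Bre}, a left-invariant Riemannian distance $d_*$ on $(\mathfrak n,*)$ satisfies $d_*(x,y)+1\asymp\|x^{-1}*y\|+1$. In particular $\Gamma$ is doubling.

The $V_j$-components of $x^{-1}*y$ and $x^{-1}\cdot y$ differ by a polynomial of weighted degree at most $j-1$. This is $O(R^{j-1})$ when $\|x\|,\|y\|\lesssim R$ and $R\geq1$. Hence the quasi-isometry and a quasi-inverse provide maps $p:\Gamma\to G$ and $q:G\to\Gamma$, preserving the identity, such that for $R\geq1$ and $T=R^{1-1/s}$,
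\begin{equation} \label{e:cone}
\begin{aligned}
d(p(a),p(b))+T&\asymp d_\Gamma(a,b)+T&&\text{for }a,b\in B_\Gamma(6R)~,\\
d_\Gamma(q(x),q(y))+T&\asymp d(x,y)+T&&\text{for }x,y\in B(0,R)~.
\end{aligned}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $n$ is large. Let $F:B_\Gamma(n)\to L^1$ satisfy $d_\Gamma(a,b)/D\leq\|F(a)-F(b)\|_1\leq d_\Gamma(a,b)$. Take $R=cn$ so that $q(B(0,R))\subset B_\Gamma(n)$, and let $\eps=sC_1/\log R$. By~\eqref{e:cone}, Proposition~\ref{prop:collapse} applies to $f=(CT)^{-1}F\circ q\circ\delta_T$ on $B(0,R^{1/s})$. Since the number $t\geq e^{1/\eps}$ it provides is large, \eqref{e:cone} also gives $\|f(x\cdot\delta_tg)-f(x)\|_1\gtrsim t/D$. Hence $1/D\lesssim\beta_\eps(g)$ whenever $\|g\|=1$. The lower bound now follows from~\eqref{e:beta-basic}.

For the upper bound put $\gamma=1-1/(2s)$ and let $R_*$ be a large constant. Given $R\geq R_*$, write $\eps=1/\log R$ and $\beta=\beta_G(\eps)$. We claim that there is a $(C/\beta)$-Lipschitz map $F_R:\Gamma\to L^1$ such that
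\begin{equation} \label{e:block}
\|F_R(a)-F_R(b)\|_1\gtrsim d_\Gamma(a,b)\quad\text{if }R^\gamma\leq d_\Gamma(a,b)\leq R~.
\end{equation}

Let $f$ be given by Theorem~\ref{thm:embedding} and let $f_1=\beta^{-1}f\circ p$. On $B_\Gamma(6R)$ this map satisfies~\eqref{e:block} and $\|f_1(a)-f_1(b)\|_1\lesssim(d_\Gamma(a,b)+T)/\beta$. Take a maximal $T$-separated set $\{y_j\}$ in $\Gamma$ and a $(C/T)$-Lipschitz partition of unity $(\chi_j)$ subordinate to the balls of radius $2T$ around its points. On $B_\Gamma(4R)$ the map $f_2=\sum_j\chi_jf_1(y_j)$ is $(C/\beta)$-Lipschitz and $\|f_2-f_1\|_1\lesssim T/\beta$. By~\eqref{e:beta-basic} this error is $o(R^\gamma)$, so $f_2$ still satisfies~\eqref{e:block} there.

Subtract from $f_2$ its value at the identity, and multiply by an $R^{-1}$-Lipschitz function equal to $1$ on $B_\Gamma(2R)$ and to $0$ outside $B_\Gamma(3R)$. This gives a $(C/\beta)$-Lipschitz map $f_3$ on $\Gamma$. If $\{z_j\}$ is a maximal $R$-separated subset of $\Gamma$, the $\ell^1$-sum of the maps $a\mapsto f_3(z_j^{-1}a)$ proves the claim, because their supports have bounded overlap.

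Let $R_k=(2n)^{\gamma^k}$. Form the $\ell^1$-sum of the maps $F_{R_k}$ with $R_k\geq R_*$ and of the map $a\mapsto\mathbf 1_{\{a\}}\in\ell^1(\Gamma)$. On $B_\Gamma(n)$ it contracts distances by at most a constant factor. By Proposition~\ref{prop:decay} its Lipschitz constant is at most
\[
2+\sum_{R_k\geq R_*}\frac C{\beta_G(1/\log R_k)}\lesssim\sum_{k\geq0}\frac{\gamma^{k/(2s)}}{\beta_G(1/\log2n)}\lesssim\frac1{\beta_G(1/\log n)}~.\qedhere
\]
\end{proof}

\section{Evaluating the formula} \label{sect:examples}

\subsection{Groups of rank two}

Let $V=\R^2$. For $a\in\R$ and $\theta\in(0,1]$ put $\nu_a=(\cos a,\sin a)$ and $\nu_a^\perp=(-\sin a,\cos a)$, and let $E(a,\theta)$ be the ellipse with semi-axes $\nu_a$ and $\nu_a^\perp/\theta$. Let $\Theta_\eps$ be the set of $\pi$-periodic $1$-Lipschitz functions $\theta:\R\to(0,1]$ with $\int_0^\pi\theta^{-2}\leq\pi/\eps$.

\begin{proposition} \label{prop:rank-two}
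If $m=2$ then, for all $g\in G$ and $\eps\in(0,1/2]$,
\[
\beta_\eps(g)\asymp\inf_{\theta\in\Theta_\eps}\ \sup_{a\in\R}\ \|g\|_{E(a,\theta(a))}~.
\]
\end{proposition}

\begin{proof}
Given $\theta\in\Theta_\eps$, set
\[
K=\frac\B2+\Big\{\frac\eps{2\pi}\int_I\sigma(b)\nu_b^\perp\,db:|\sigma|\leq\theta^{-2}\Big\}~,
\]
where $I$ is any interval of length $\pi$. Then $\B/2\subset K\subset\B$. Let $X\in\partial K$ have outer normal $\nu_a$, and center $I$ at $a$. The point $X$ corresponds to $\sigma(b)=\operatorname{sign}(a-b)\theta(b)^{-2}$. Write $t=\theta(a)$. Since $\theta\leq2t$ on $(a-t,a+t)$, we stay in $K$ if we add $(2t)^{-2}$ to $\sigma$ on $(a,a+t)$, or if we subtract it on $(a-t,a)$. Hence both points $X\pm\eps\nu_a^\perp/(8\pi t)$ are within distance $\eps/2$ of $K$. So $M_K(X,\eps)$ contains $\eps\nu_a^\perp/(8\pi t)$ as well as $\eps\B/2$, and therefore it contains $c\eps E(a,t)$. This proves one inequality.

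Conversely let $\B/2\subset K\subset\B$ and $h(a)=h_K(\nu_a)$. The distribution $\mu=h''+h$ is a positive $\pi$-periodic measure with $0<\mu([0,\pi))\leq\pi$. For $t\in(0,1]$,
\begin{multline*}
h(a+t)+h(a-t)-2h(a)\cos t=\int\sin\big((t-|a-b|)_+\big)\,d\mu(b)\\
\leq F_a(t):=\int(t-|a-b|)_+\,d\mu(b)~.
\end{multline*}
Define $\theta_0(a)>0$ by $F_a(\theta_0(a))=40\eps$. This function is $\pi$-periodic, and it is $1$-Lipschitz because $F_{a'}(t+|a-a'|)\geq F_a(t)$. So if $\theta_0(a)>|a-b|$, then $\theta_0(a)-|a-b|\leq\theta_0(b)$ and $3\theta_0(a)\geq\theta_0(b)+|a-b|$. By Fubini's theorem and periodicity,
\[
40\eps\int_0^\pi\theta_0^{-2}\leq\int_{[0,\pi)}\int_\R\frac{9\,\theta_0(b)}{(\theta_0(b)+|a-b|)^2}\,da\,d\mu(b)\leq18\pi~.
\]
Hence $\theta=\min\{\theta_0,1\}$ belongs to $\Theta_\eps$. Let $X\in\partial K$ have outer normal $\nu_a$ and let $Y\in M_K(X,\eps)$. Then $|\langle Y,\nu_b\rangle|\leq h(b)-\langle X,\nu_b\rangle+\eps$ for every $b$. The case $b=a$ gives $|\langle Y,\nu_a\rangle|\leq\eps$. Adding the cases $b=a\pm\theta(a)$ gives $2\sin\theta(a)\,|\langle Y,\nu_a^\perp\rangle|\leq42\eps$. Thus $M_K(X,\eps)\subset C\eps E(a,\theta(a))$.
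\end{proof}

\subsection{Prescribing the exponent}

\begin{proof}[Proof of Theorem~\ref{thm:examples}~$(i)$ and $(ii)$]
Choose $s$ so that $s$ and $\alpha s$ are positive even integers. Put $k=(4\alpha-1)s$ and $l=(1-2\alpha)s$. These are positive even integers with $k+2l=s$ and $k+l=2\alpha s$. Let $q=0$ in case $(i)$ and $q=\alpha s$ in case $(ii)$. In both cases $q\leq k$, so
\[
P(x,y)=x^q(x^2+y^2)^{(k-q)/2}
\]
is a binary form of degree $k$. We also regard it as a linear form on $\Sym^k\R^2$.

Let $\mathfrak f=\mathfrak f_1\oplus\dots\oplus\mathfrak f_s$ be the free nilpotent Lie algebra of step $s$ on the standard basis $X,Y$ of $\R^2$. The element $\ad_{[X,Y]}^{l-1}\ad_X^k[X,Y]$ of $\mathfrak f_s$ is nonzero, since linearly independent elements of a free Lie algebra do not commute. It is a highest weight vector of weight $k$ for $SL_2$. By complete reducibility there is an $SL_2$-equivariant surjection $T:\mathfrak f_s\to\Sym^k\R^2$ defined over $\Q$. Let $G$ be the Carnot group with Lie algebra $\mathfrak f/\ker(P\circ T)$. This algebra is defined over $\Q$, so $X$ and $Y$ generate a lattice $\Gamma$ of $G$~\cite{Mal}, whose asymptotic cone is $G$. We compute $\beta_G(\eps)$ for small $\eps$ from~\eqref{e:layers} and Proposition~\ref{prop:rank-two}.

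First let $Z\in V_j=\mathfrak f_j$ with $j<s$ and $\|Z\|=1$. Fix $a$ and let $e=(\nu_a,\nu_a^\perp)$. Decompose $Z=\sum_iZ^{(i)}$ according to the number $i$ of letters $\nu_a^\perp$. By Lemma~\ref{lem:coordinates}, for $t\in(0,1]$,
\[
\|Z\|_{E(a,t)}^{2j}+\|Z\|_{E(a+\pi/2,t)}^{2j}\asymp\sum_i\big(t^{2i}+t^{2(j-i)}\big)|Z^{(i)}|_e^2\gtrsim t^j~.
\]
If $\theta\in\Theta_\eps$, Chebyshev's inequality provides $a$ such that $\theta(a)$ and $\theta(a+\pi/2)$ are both at least $\sqrt\eps/2$. Hence $\beta_\eps(Z)\gtrsim\eps^{1/4}$.

The top layer $V_s$ is a line. Let $Z$ be its element on which $P\circ T$ equals $1$. By Lemma~\ref{lem:coordinates}, $\|Z\|_{E(a,t)}^{-s}$ is comparable to the largest value of $|P\circ T|$ on the brackets of length $s$ in $\nu_a$ and $\nu_a^\perp/t$. The linear map $A$ sending $X,Y$ to these two vectors has determinant $1/t$, and $T\circ A=(\det A)^l\,\Sym^kA\circ T$. Since $T$ is onto,
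\begin{align*}
\|Z\|_{E(a,t)}^{-s}&\asymp t^{-l}\max_{0\leq i\leq k}\big|P\big(\nu_a^i(\nu_a^\perp/t)^{k-i}\big)\big|\\
&\asymp t^{-k-l}\max_{|\tau|\leq t}|P(\nu_a^\perp+\tau\nu_a)|\asymp t^{-2\alpha s}(|\sin a|+t)^q~.
\end{align*}

In case $(i)$ this reads $\|Z\|_{E(a,t)}\asymp t^{2\alpha}$. The least value of $\sup\theta$ on $\Theta_\eps$ is $\sqrt\eps$, so $\beta_\eps(Z)\asymp\eps^\alpha$.

In case $(ii)$ we get $\beta_\eps(Z)\asymp\inf_{\theta\in\Theta_\eps}w(\theta)^\alpha$, where
\[
w(\theta)=\sup_a\frac{\theta(a)^2}{|\sin a|+\theta(a)}\leq1~.
\]
With $w=w(\theta)$ we have $\theta(a)^2\lesssim w(|\sin a|+w)$. Hence $1/\eps\gtrsim w^{-1}\log(1+1/w)$, which gives $w\gtrsim\eps\log(1/\eps)$. Conversely let $w=C\eps\log(1/\eps)$ with $C$ large. For small $\eps$ the function $\theta(a)=\sqrt{w(|\sin a|+w)}$ belongs to $\Theta_\eps$ and satisfies $w(\theta)\leq w$. So $\beta_\eps(Z)\asymp(\eps\log(1/\eps))^\alpha$.

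Since $\alpha>1/4$, the top layer determines the order of $\beta_G(\eps)$ in both cases, and Theorem~\ref{thm:main} concludes the proof.
\end{proof}

\subsection{Unitriangular groups}

\begin{proof}[Proof of Theorem~\ref{thm:examples}~$(iii)$]
The upper bound follows from~\eqref{e:beta-basic} and Theorem~\ref{thm:main}. For the lower bound we may take $k=4$, because the $4\times4$ group is a retract of the larger ones and is therefore undistorted in them. Then $V=\R^3$ is the superdiagonal and $V_3$ is spanned by the corner matrix $Z$. For $A=(a_1,a_2,a_3)$ and $B=(b_1,b_2,b_3)$,
\begin{equation} \label{e:triple}
[A,[A,B]]=(a_1a_2b_3-2a_1b_2a_3+b_1a_2a_3)Z~.
\end{equation}

Let $K$ be the $\ell^4$-ball of radius $1/2$, let $X=(x_1,x_2,x_3)\in\partial K$, and put $M=M_K(X,\eps)$. Expanding the fourth powers shows that $Y=(y_1,y_2,y_3)$ satisfies $\|Y\|_M\lesssim1$ provided
\begin{equation} \label{e:ell4}
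\Big|\sum_ix_i^3y_i\Big|+\sum_i(x_i^2y_i^2+y_i^4)\lesssim\eps~.
\end{equation}
Name the indices so that $|x_i|\geq|x_j|\geq|x_l|$. Let $t=\max\{|x_j|,\eps^{1/4}\}$ and $\lambda=\sqrt\eps/t$. In the standard basis set
\[
B=\lambda\big(e_l-(x_l/x_i)^3e_i\big)~,\qquad A=\begin{cases}\lambda\big(e_j-(x_j/x_i)^3e_i\big)&\text{if }t=|x_j|~,\\ \lambda e_j+\eps e_i&\text{otherwise}~.\end{cases}
\]
Both vectors satisfy~\eqref{e:ell4}, so $\|[A,[A,B]]\|_M\lesssim1$ by Lemma~\ref{lem:coordinates}. Since $a_l=0$, the coefficient in~\eqref{e:triple} has modulus at least $|a_ia_jb_l|\geq\lambda^3t^3=\eps^{3/2}$. Hence $\|Z\|_M\lesssim\eps^{-1/2}$ and $\beta_G(\eps)\lesssim\sqrt\eps$.
\end{proof}

\begin{remark} \label{rk:final}
The exponents $1/4$ and $1/2$ are attained by the Heisenberg groups~\cite{NY1,NY2}, and no exponent outside $[1/4,1/2]$ can occur. Indeed $\beta_G(\eps)\gtrsim\eps^{1/2}$ by~\eqref{e:beta-basic}. On the other hand, for $X\in\partial\B$ the body $M_\B(X,\eps)$ contains an ellipsoid with one semi-axis of length $c\eps$ and the others of length $c\sqrt\eps$. So Lemma~\ref{lem:coordinates} gives $\beta_\eps(Z)\lesssim\eps^{1/4}\|Z\|$ for $Z\in V_2$.

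Theorem~\ref{thm:main} is a variational formula, and we have put it in closed form only for the groups of this section. We do not know whether $\beta_G(\eps)$ is always comparable to $\eps^a(\log(1/\eps))^b$, as $\eps\to0$, for some rational numbers $a$ and $b$.
\end{remark}

\end{document}
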